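\documentclass{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Self attracting walks on graphs of bounded degree: almost sure localization in the triangle-free and lazy cases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the vertex-reinforced random walk
$$\PP(X_{n+1}=w\mid\mathcal{F}_n)=\one_{\{w\sim X_n\}}\frac{Z_n(w)}{\sum_{v\sim X_n}Z_n(v)},\qquad Z_n(v)=1+\#\{k\leqslant n: X_k=v\},$$
almost surely visits only finitely many vertices on every triangle-free graph of bounded degree. This settles Volkov's conjecture for these graphs, with no assumption of growth, symmetry or bipartiteness. The same conclusion holds on every graph of bounded degree with a loop at each vertex. On an arbitrary graph of bounded degree, the range is either finite or eventually larger than $(\log n)^\gamma$ for every $\gamma<1$.
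\end{abstract}

\textit{keywords:} reinforced process, self-attracting walk, localization, time reversal, replicator dynamics.

MSC 60K35, 60G17, 60J10

\section{Introduction}
Let $G$ be a connected graph in which every vertex has at most $D$ neighbours. Loops are allowed, and $v\sim v$ when $v$ carries one. We study the long time behaviour of the \textit{vertex-reinforced random walk} of Pemantle \cite{Pem}. It starts at a vertex $X_0=o$ and moves according to
\begin{equation}\label{walk}
\PP(X_{n+1}=w\mid\mathcal{F}_n)=\one_{\{w\sim X_n\}}\frac{Z_n(w)}{R_n(X_n)},
\end{equation}
where $Z_n(v)=1+\#\{0\leqslant k\leqslant n:X_k=v\}$ is the \textit{weight} of $v$ and $R_n(v)=\sum_{w\sim v}Z_n(w)$. We write $N_n$ for the number of vertices visited up to time $n$.

Our motivation comes from the self-attracting diffusions
\begin{equation}\label{sde}
dX_t=\sigma dW_t+\int_0^t\nabla V_{X_s}(X_t)\,ds\,dt,
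\end{equation}
in which a particle climbs a potential that it accumulates without normalization. Almost sure convergence was obtained for monotone forces in \cite{CLJ,Rai,HR}. C.-E. Gauthier \cite{Gau} proved it on the sphere for $V_y(x)=\langle x,y\rangle$, where monotonicity fails but symmetry reduces the problem to two real variables.

The walk (\ref{walk}) is the discrete counterpart of (\ref{sde}). Indeed, let it wait a time $1/R_n(v)$ at $v$, which is the mean holding time of a process jumping to $w$ at rate $Z(w)$. In this clock (see Lemma \ref{basic}),
$$\log Z(w)=\int_0^t\one_{\{X_s\sim w\}}ds+O(1).$$
Thus the walk also climbs an accumulated potential, whose kernel is the adjacency matrix. For both models, the basic question is whether accumulated attraction forces localization when no order and no symmetry are available. For the walk, the classical results are the following.

\begin{theorem}(Pemantle, Volkov \cite{PV}; Tarr\`es \cite{Tar})
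On $\mathbb{Z}$, the range is almost surely finite, and exactly five points are visited infinitely often.
\end{theorem}

\begin{theorem}(Volkov \cite{Vol})
If $G$ has no loops, the range is finite with positive probability. If $G$ is a tree, it is finite almost surely.
\end{theorem}

In 2001, S. Volkov also stated the general problem.

\begin{conjecture}(Volkov \cite{Vol})\label{conj}
On every graph of bounded degree without loops, the range is almost surely finite.
\end{conjecture}

M. Bena\"im and P. Tarr\`es \cite{BT} extended localization with positive probability to a large class of weighted graphs, possibly with loops. Almost sure localization on graphs of bounded degree is known for strong reinforcement, where $Z$ is replaced in (\ref{walk}) by a suitable superlinear function of $Z$ \cite{BRS,CT}. These results do not cover the linear case. On a tree, the numbers of crossings of an edge in the two directions differ by at most one, and cycles destroy this balance.

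The main result of this paper is the following.

\begin{theorem}\label{Main1}
Let $G$ have bounded degree, and assume that either
\begin{enumerate}
\item[(i)] $G$ has no loops and no triangles, or
\item[(ii)] every vertex of $G$ carries a loop.
\end{enumerate}
Then the walk almost surely visits only finitely many vertices.
\end{theorem}

Case (i) proves Conjecture \ref{conj} for all triangle-free graphs, whatever their growth and their longer cycles. Case (ii) is the \textit{lazy} walk, which may also stay where it is. Its kernel is maximal on the diagonal, like that of \cite{Gau}, and the graph is then arbitrary. We do not settle Conjecture \ref{conj} for graphs with triangles. However, the second half of our proof is valid for them too.

\begin{theorem}\label{Main2}
Let $G$ be any graph of bounded degree and let $0<\gamma<1$. Almost surely, either the range is finite or $N_n>(\log n)^\gamma$ for all large $n$.
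\end{theorem}

Several of our tools have earlier sources. The martingales of Lemma \ref{basic} are those used on $\mathbb{Z}$ in \cite{Tar}. The link with the replicator equation is due to \cite{Pem,Ben,BT}, and convergence for that equation to \cite{LA}. The use of the \L ojasiewicz inequality in the presence of errors is standard in stochastic approximation, see \cite{Tad}. Our time reversal is in the spirit of the one known for self-repelling processes \cite{TTV}, and our monotone quantities are relatives of the potential of fictitious play \cite{MS}.

\subsection{Reformulation of the problem}
We say that step $k$, from $X_k$ to $X_{k+1}$, \textit{lasts} $1/R_k(X_k)$, and we set
$$T_n(v)=\sum_{k<n}\frac{\one_{\{X_k=v\}}}{R_k(v)},\qquad S_n(v)=\sum_{w\sim v}T_n(w),\qquad t_n=\sum_vT_n(v).$$
The \textit{level} of $v$ is $u_n(v)=\log Z_n(v)$. We put $h_n=\max_vu_n(v)$ and $\Lambda_n=\sum_vu_n(v)$. For $v\sim w$, consider the martingale
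$$M_n(v,w)=\sum_{k<n}\frac{\one_{\{X_k=v,\,X_{k+1}=w\}}}{Z_k(w)}-T_n(v),$$
and let $\xi(v)=\max_{w\sim v}\sup_n|M_n(v,w)|$. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $D$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] For every stopping time $\sigma$ and $x>0$, on $\{\sigma<\infty\}$,
$$\PP\Big(\sup_{n\geqslant\sigma}|M_n(v,w)-M_\sigma(v,w)|\geqslant x\;\Big|\;\mathcal{F}_\sigma\Big)\leqslant4e^{-x/2}.$$
\item[(b)] If $\Delta$ denotes the increment between two times, then
$$|\Delta u(w)-\Delta S(w)|\leqslant1+\sum_{v\sim w}|\Delta M(v,w)|.$$
In particular $|u_n(w)-S_n(w)|\leqslant2+\sum\xi(v)$, the sum being over the neighbours of $w$ visited by time $n$.
\item[(c)] $\exp(\Lambda_n-Dt_n)$ is a supermartingale.
\item[(d)] $Z_n(v)\leqslant2R_n(v)$ and $T_{n+1}(v)\leqslant2u_n(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $\theta=\pm\frac12$, the process $e^{-\theta(T_n(v)-T_\sigma(v))}\prod(1+\theta/Z_k(w))$ is a supermartingale, where the product runs over the jumps from $v$ to $w$ with $\sigma\leqslant k<n$. The $Z_k(w)$ in this product are distinct integers, and $\log(1+y)\geqslant y-y^2$ for $|y|\leqslant\frac12$. So the process is at least $\exp(\theta(M_n-M_\sigma)-\frac12)$, and the maximal inequality applies.

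(b) The sum of $1/Z_k(w)$ over all the jumps into $w$ is a segment of the harmonic series. It lies between $\Delta u(w)$ and $\Delta u(w)+1$.

(c) We have $\EE(e^{\Lambda_{n+1}-\Lambda_n}\mid\mathcal{F}_n)\leqslant1+D/R_n(X_n)$.

(d) Every visit to $v$ after time $0$ follows a visit to a neighbour, so $Z_n(v)\leqslant1+R_n(v)$. Hence $T_{n+1}(v)\leqslant\sum_{j=2}^{Z_n(v)}2/j$.
\end{proof}

\medskip
Section \ref{guide} states five lemmas and derives both theorems from them. The lemmas are proved in Sections \ref{first} and \ref{second}.

\section{Guideline of the proof of Theorem \ref{Main1}}\label{guide}
We first prove that the range is very small compared with the top level $h_n$. We then prove that such a range is finite.

\subsection{A bound on the range}
In this subsection, $G$ satisfies (i) or (ii). A \textit{core} $\Gamma$ is the pair of endpoints of an edge in case (i), and a single vertex in case (ii). Let $\Gamma_j$ be the set of vertices at distance $j$ from $\Gamma$, and call the vertices of $\Gamma_1$ \textit{leaves}. We leave aside the boundedly many cores within distance $1$ of $o$. For the others, $\sigma_\Gamma$ denotes the time of the first visit to $\Gamma_1$.

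\begin{lemma}\label{trap}
Let $Q$ be large. On the event that $\sigma_\Gamma<\infty$, $Z_{\sigma_\Gamma}\leqslant Q$ on $\Gamma_2$ and $u_{\sigma_\Gamma}\leqslant Q$ on $\Gamma_3$, the walk stays in $\Gamma\cup\Gamma_1\cup\Gamma_2$ forever after $\sigma_\Gamma$ with conditional probability at least $Q^{-C}$.
\end{lemma}

Heavy vertices near a core are the obstacle to using this lemma. We show that they would often make the walk fall from a low level to a much higher one, and that such falls are rare.

Fix a large number $h$ and an integer $n_0$, and set
$$\sigma=n_0\wedge\min\{n:h_n\geqslant h\},\qquad N=N_\sigma,\qquad L=\sqrt{\log h},\qquad\lambda=L^{1/4}.$$
A step $k$ from $v$ to $w$ is a \textit{fall of depth $x$} if
$$Z_k(v)R_k(v)\leqslant e^{6L}\qquad\text{and}\qquad R_{k+1}(w)\geqslant e^xZ_k(v)Z_{k+1}(w)^2.$$

\begin{lemma}\label{falls}
For $x>0$, the expected number of falls of depth $x$ among the steps $k<\sigma+4$ is at most $1+Cx^{-1}\log h\,\EE N$.
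\end{lemma}

A vertex $v$ is \textit{irregular} if it is visited by time $\sigma$ and $\xi(v)>\lambda$. Let $\Xi$ be the sum of $\xi(v)$ over the irregular vertices. Applying Lemma \ref{basic}(a) at the first visit to each vertex gives
\begin{equation}\label{Xi}
\EE\,\Xi\leqslant Ce^{-\lambda/3}\EE N.
\end{equation}
A vertex $v$ is \textit{early} if $T_n(v)\geqslant2\lambda$ and $u_n(v)\leqslant L$ for some $n\leqslant\sigma$. A core is early if all its vertices are. Let $\mathcal{E}$ be the number of early cores. The next lemma says that high levels have to be fed by activity at low levels.

\begin{lemma}\label{feed}
We have $\#\{v:u_\sigma(v)>5L\}\leqslant C(\log h)^3(\mathcal{E}+\Xi)$.
\end{lemma}

\begin{proposition}\label{range}
For all large $h$ and all $n_0$, $\EE N\leqslant\exp(C\sqrt{\log h})$.
\end{proposition}
\begin{proof}
Put $Q=e^{30L}$. A core with $\sigma_\Gamma\leqslant\sigma$ is classified according to the levels at time $\sigma_\Gamma$. It is \textit{blocked} if some vertex of $\Gamma_2$ has level above $5L$. It is \textit{exposed} if it is not blocked and some vertex of $\Gamma_3$ has level above $Q$. Otherwise it is \textit{free}.

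A path can be trapped, in the sense of Lemma \ref{trap}, near at most $C$ cores. So the number $\mathcal{P}$ of free cores satisfies
\begin{equation}\label{free}
\EE\mathcal{P}\leqslant CQ^C.
\end{equation}

Let $\Gamma$ be exposed. From $X_{\sigma_\Gamma}$, a path of at most four steps through $\Gamma$ and a leaf reaches a vertex of $\Gamma_2$ that has a neighbour of level above $Q$. Each of these steps has probability at least $e^{-6L}$, and the last one is a fall of depth $Q/2$. A given step arises in this way for at most $C$ cores. By Lemma \ref{falls},
\begin{equation}\label{exposed}
\EE\,\#\{\text{exposed cores}\}\leqslant Ce^{24L}+Ce^{-6L}\log h\,\EE N.
\end{equation}

Let $\Gamma$ be blocked and early. There are $v\in\Gamma$ and a leaf $y\sim v$ such that $R(y)>e^{5L}$ from time $\sigma_\Gamma$ on. Let $n$ be as in the definition of early for $v$. The visits to $v$ before $n$ with $R(v)>e^L$ last at most $1$ in total. The others come first, and last at least $2\lambda-1$. If $v$ is not irregular, the sum of $1/Z_k(y)$ over the jumps from $v$ to $y$ made at these visits is therefore at least $\lambda-1$. The denominators are distinct, so there are at least $e^{\lambda-2}$ such jumps. Each has $Z_k(v),R_k(v)\leqslant e^L$ and $Z_{k+1}(y)\leqslant e^L+1$, so it is a fall of depth $1$. Hence
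\begin{equation}\label{blocked}
\EE\,\#\{\text{blocked early cores}\}\leqslant C\EE\,\Xi+Ce^{-\lambda}\log h\,\EE N.
\end{equation}

Finally, every visited vertex belongs to a core. That core is free, or is one of those left aside, or lies within distance $3$ of a vertex with $u_\sigma>5L$. By Lemma \ref{feed},
$$N\leqslant C+C\mathcal{P}+C(\log h)^3(\mathcal{E}+\Xi).$$
An early core that was not left aside is free, exposed or blocked. So (\ref{Xi})--(\ref{blocked}) give
$$\EE N\leqslant e^{CL}+C(\log h)^4e^{-\lambda/3}\EE N.$$
Since $\lambda=(\log h)^{1/8}$ and $N\leqslant n_0+1$, the last term can be absorbed when $h$ is large.
\end{proof}

\subsection{From a small range to a finite range}
Here $G$ is any graph of bounded degree. We work on the event
$$\mathcal{A}=\{N_n\leqslant(\log n)^\gamma\text{ for infinitely many }n\}.$$
All statements hold almost surely on $\mathcal{A}$, and constants may be random.

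\begin{lemma}\label{linear}
There is $\mu\in(0,\infty)$ such that
\begin{enumerate}
\item[(a)] $h_n\to\infty$, $t_n/h_n\to\mu$ and $\sup_v|u_n(v)-S_n(v)|=o(h_n)$;
\item[(b)] $\sum_vT_n(v)(h_n-u_n(v))=o(h_n^2)$;
\item[(c)] for each $\delta>0$, the steps $n$ with $u_n(X_n)\leqslant(1-\delta)h_n$ have finite total duration.
\end{enumerate}
\end{lemma}

By Lemma \ref{basic}(c), $\Lambda_n\leqslant Dt_n+O(1)$. So for large $n$, at most $\kappa:=\lceil2D\mu\rceil+1$ vertices have level at least $h_n/2$. We now use the top level as a parameter:
$$\nu(s)=\min\{n:h_n\geqslant s\},\qquad\tau(s)=T_{\nu(s)},\qquad p(s)=\tau(s)/s.$$
These vectors are measured in the $\ell^1$ norm $\Vert\cdot\Vert$. By Lemma \ref{linear}(a), uniformly in $s'\geqslant s\to\infty$ and in $v$,
\begin{equation}\label{lip}
\Vert\tau(s')-\tau(s)\Vert=\mu(s'-s)+o(s'),\qquad\frac{u_n(v)}{h_n}=\sum_{w\sim v}p(h_n)(w)+o(1).
\end{equation}

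\begin{definition}
Let $0<\delta\leqslant\frac14$. A set $\Sigma$ is a $\delta$-summit on $[s_0,s_1]$ if, for $\nu(s_0)\leqslant n\leqslant\nu(s_1)$, we have $u_n\geqslant(1-\delta/100)h_n$ on $\Sigma$ and $u_n\leqslant(1-\delta)h_n$ off $\Sigma$.
\end{definition}

\begin{lemma}\label{affine}
Let $0<\delta\leqslant\frac14$ and $\epsilon>0$. For all large $s_0$ and all $s_1\geqslant s_0$, if there is a $\delta$-summit on $[s_0,s_1]$, then there is a vector $q$ such that
$$\Vert\tau(s)-\tau(s_0)-(s-s_0)q\Vert\leqslant\epsilon s\qquad\text{for all }s\in[s_0,s_1].$$
\end{lemma}

\noindent\textbf{Proof of Theorem \ref{Main2}.} We show that the range is finite on $\mathcal{A}$.

\textit{Step I:} Put $\delta_i=400^{-i}/4$ and $\eta=\delta_\kappa/400$. The $\kappa+1$ intervals $(1-2\delta_i,1-\delta_i/200]$, $0\leqslant i\leqslant\kappa$, are disjoint and contained in $(\frac12,1)$. For large $s$, one of them therefore contains no value of $u_{\nu(s)}/h_{\nu(s)}$. Call its parameter $\delta(s)$, and let $\Sigma(s)$ be the set of vertices whose value lies above it. By (\ref{lip}), for large $s$,
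\begin{equation}\label{persist}
\sup_{s\leqslant s'\leqslant s_1}\Vert p(s')-p(s)\Vert\leqslant\eta\quad\Longrightarrow\quad\Sigma(s)\text{ is a }\delta(s)\text{-summit on }[s,s_1].
\end{equation}

\textit{Step II:} By (\ref{lip}), the left side of (\ref{persist}) holds for $s_1=(1+\eta/3\mu)s$. By Lemma \ref{affine}, $\tau$ is within $o(s)$ of an affine function on each such interval. Covering by overlapping intervals, for fixed $a>1$ we get $\tau(s')=\alpha+s'\beta+o(s)$ on $[s/a,2s]$. By (\ref{lip}), $\Vert\beta\Vert\leqslant\mu+o(1)$, and then $\Vert\alpha\Vert\leqslant2\mu s/a+o(s)$. Since $a$ is arbitrary,
\begin{equation}\label{slow}
\sup_{s\leqslant s'\leqslant2s}\Vert p(s')-p(s)\Vert\to0.
\end{equation}

\textit{Step III:} Take $\epsilon=\eta/10$ and fix a large $s$. Suppose that the left side of (\ref{persist}) holds for some $s_1\geqslant2s$, as it does for $s_1=2s$. Let $q$ be given by Lemma \ref{affine} on $[s,s_1]$. Evaluating at $2s$ and using (\ref{slow}), we find $\Vert q-p(s)\Vert\leqslant3\epsilon$. Hence $\Vert p(s')-p(s)\Vert\leqslant4\epsilon$ on $[s,s_1]$. By (\ref{slow}) again, the left side of (\ref{persist}) holds for $2s_1$.

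By induction, $\Sigma(s)$ remains a summit forever. By Lemma \ref{linear}(c), the total time spent outside this finite set is finite.

At step $n$, the conditional probability of jumping to an unvisited vertex is at most $D/R_n(X_n)$. Apply the conditional Borel-Cantelli Lemma to the steps made from outside $\Sigma$, for each of the countably many finite sets $\Sigma$. It shows that finitely many vertices are discovered from outside $\Sigma(s)$. At most $D\kappa$ are discovered from inside. \ \rule{0.5em}{0.5em}

\medskip
\noindent\textbf{Proof of Theorem \ref{Main1}.} Letting $n_0\to\infty$ in Proposition \ref{range} gives $\EE N_{\nu(h)}\leqslant\exp(C\sqrt{\log h})$. In particular $\nu(h)$ is almost surely finite, since a walk with bounded weights has infinite range. By Fatou's Lemma, $\liminf_hh^{-1/3}N_{\nu(h)}=0$ almost surely. As $h\leqslant\log(\nu(h)+2)$, the event $\mathcal{A}$ with $\gamma=\frac12$ has probability one. Theorem \ref{Main2} concludes. \ \rule{0.5em}{0.5em}

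\section{Proofs of Lemmas \ref{trap}, \ref{falls} and \ref{feed}}\label{first}
\subsection{Proof of Lemma \ref{trap}.}
For a leaf $w$, define $w^*\in\Gamma$ as follows. In case (ii), it is the only vertex of $\Gamma$. In case (i), it is the vertex of $\Gamma$ that is not adjacent to $w$. In both cases,
\begin{equation}\label{dom}
\begin{array}{l}
\text{every neighbour of }w\text{ in }\Gamma\cup\Gamma_1\text{ is a neighbour of }w^*,\\
\text{every neighbour of }w^*\text{ in }\Gamma\text{ is a neighbour of }w.
\end{array}
\end{equation}
In case (i), the first property holds because two neighbours of the same vertex are never adjacent.

\textit{Step I:} Put $m=\lceil Q^4\rceil$. At time $\sigma_\Gamma$, all leaves have weight at most $2$. The walk enters $\Gamma$ at the next step with probability at least $1/(DQ)$. It then stays in $\Gamma$ until all vertices of $\Gamma$ have weight $m$, with probability at least
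$$\prod_{j=1}^m(1+2D/j)^{-2}\geqslant(m+1)^{-4D}.$$
It suffices to show that, from this moment, the walk stays in $W=\Gamma\cup\Gamma_1\cup\Gamma_2$ with probability at least $\frac12$. Increments $\Delta$ are measured from this moment.

\textit{Step II:} By Lemma \ref{basic}(a), there is a constant $x_0$ such that, with probability at least $\frac34$, no martingale $M(v,\cdot)$ with $v\in W$ ever moves by $x_0$. Let $z$ be the smallest current weight in $\Gamma$, and let $\theta_j=\sum_{v\in\Gamma_j}\Delta T(v)$. Let $\zeta$ be the first time at which one of the following occurs:
\begin{enumerate}
\item one of these martingales has moved by $x_0$;
\item the walk is in $\Gamma_2$ and $\log z\leqslant Q^2$;
\item the walk is outside $W$, or $\theta_2>1$.
\end{enumerate}
Before $\zeta$, we have $|\Delta u-\Delta S|\leqslant C$ on $W$. For a leaf $w$, (\ref{dom}) gives $-\theta_1\leqslant\Delta S(w)-\Delta S(w^*)\leqslant1$. Therefore
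$$ce^{-\theta_1}Z(w^*)/m\leqslant Z(w)\leqslant CZ(w^*)/m.$$
In case (i), with $\Gamma=\{a,b\}$, it follows that $Z(b)\leqslant2R(b)\leqslant3Z(a)$, and symmetrically. So in both cases $Z(w)\leqslant Cz/m$ for every leaf.

A visit to a leaf $w$ of weight $j$ thus lasts at most $1/z\leqslant C/(mj)$. Summing over $j$, we obtain
\begin{equation}\label{leaf}
\theta_1\leqslant\frac Cm\log z,
\end{equation}
even if the current step is included. Moreover, $\Delta S\leqslant\theta_1+1$ on $\Gamma_2$, so $Z\leqslant CQz^{C/m}$ there.

\textit{Step III:} Before $\zeta$ and while $\log z\leqslant Q^2$, the weights on $\Gamma_2$ are still at most $Q$. By (\ref{leaf}), the conditional probabilities of entering $\Gamma_2$ during this period add up to at most $CQ\cdot Q^2/m\leqslant C/Q$. This bounds the probability that $\zeta$ is caused by the second event.

Suppose now that the walk is at $x\in\Gamma_2$ before $\zeta$, so that $\log z>Q^2$. By Step II, all leaves have weight at least $z^{0.9}$, while all vertices of $\Gamma_2\cup\Gamma_3$ have weight at most $z^{0.1}$. The duration of the step and the probability of leaving $W$ are then both at most
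$$Dz^{-0.8}\leqslant De^{-0.6Q^2}Z(x)^{-2}.$$
The sum of these bounds over all such visits is at most $Ce^{-0.6Q^2}$. So $\theta_2$ cannot exceed $1$, and the third event causes $\zeta$ with probability at most $C/Q$. Hence $\zeta=\infty$ with probability at least $\frac12$. \ \rule{0.5em}{0.5em}

\subsection{Proof of Lemma \ref{falls}.}
For a path $\omega=(x_0,\ldots,x_n)$ starting at $o$, set
$$\hat p_k=\frac{Z_k(x_k)}{R_{k+1}(x_{k+1})},\qquad\varphi_k=\log^+\frac{R_{k+1}(x_{k+1})}{Z_k(x_k)Z_{k+1}(x_{k+1})^2}.$$
The $\hat p_k$ are the transition weights of a reversed walk, which erases weight as it moves. We have $Z_k(x_{k+1})=Z_{k+1}(x_{k+1})-1$ and $\prod_{k=0}^n(1-1/Z_k(x_k))=\prod_v1/Z_n(v)$. So (\ref{walk}) gives the exact identity
\begin{equation}\label{reversal}
\PP(\omega)=\frac{Z_n(x_n)R_n(x_n)}{R_0(o)\prod_vZ_n(v)}\prod_{k<n}\hat p_k.
\end{equation}

Given $x_{k+1}=w$ and $Z_{k+1}$, the configuration $Z_k$ is determined. The sum of $\hat p_ke^{\varphi_k}$ over the possible values of $x_k$ is at most $1+D/Z_{k+1}(w)^2$. By induction on the length, the sum over all paths with a given end state $(x,Z)$ and $r$ visited vertices satisfies
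\begin{equation}\label{backsum}
\sum_\omega\prod_k\hat p_ke^{\varphi_k}\leqslant\prod_w\prod_{j=2}^{Z(w)}(1+D/j^2)\leqslant e^{Dr}.
\end{equation}

Call a time $n$ \textit{low} if $Z_n(X_n)R_n(X_n)\leqslant e^{6L}$ and $h_n\leqslant h+1$. There are at most $D^{2r}$ connected sets of $r$ vertices containing $o$. For each of them there are $r$ choices of $x$, and the sum of $\prod_v1/Z(v)$ over the weights at most $e^{h+1}$ is at most $(h+1)^r$. By (\ref{reversal}) and (\ref{backsum}), for large $h$,
$$\sum_n\EE\Big[\one_{\{n\text{ low}\}}h^{-2N_n}\exp\sum_{k<n}\varphi_k\Big]\leqslant e^{6L}\sum_{r\geqslant1}r\Big(\frac{D^2e^D(h+1)}{h^2}\Big)^r\leqslant e^{6L}.$$
Let $\Psi=\sum_{k<n}\varphi_k$, where $n$ is the last low time not exceeding $\sigma+4$. Since $N_n\leqslant N+4$, we get $\EE\exp(\Psi-2(N+4)\log h)\leqslant e^{6L}$. By Jensen's inequality, $\EE\Psi\leqslant C\log h\,\EE N$.

A fall of depth $x$ with $k<\sigma+4$ starts at a low time and has $\varphi_k\geqslant x$. All such falls, except possibly the last, contribute to $\Psi$. So there are at most $1+\Psi/x$ of them. \ \rule{0.5em}{0.5em}

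\subsection{Proof of Lemma \ref{feed}.}
The argument is pathwise, and all times are at most $\sigma$. A vertex is \textit{clean} if no irregular vertex lies within distance $2$ of it. A clean vertex and its neighbours satisfy $|u-S|\leqslant D\lambda+2$.

A step made from $x$ is \textit{ordinary} if $\log R(x)\leqslant u(x)+\sqrt{u(x)}$. The other steps from $x$ last in total at most $\sum_jj^{-1}e^{-\sqrt{\log j}}<\infty$. The step is \textit{good} if it is ordinary and $T(x)\geqslant8D\lambda$. Let $T'_n(x)$ be the total duration of the good steps from $x$ before $n$, so that $T'\geqslant T-C\lambda$.

Consider a good step from a clean vertex $x$ of level at least $L/(2D)$, and write $s=S(x)$. Since $\lambda$ is negligible compared with $\sqrt L$, we have at that time
\begin{equation}\label{nb}
\max_{w\sim x}S(w)\leqslant s+2\sqrt s,\qquad\sum_{w\sim x}T'(w)\geqslant s-\sqrt s.
\end{equation}

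\textit{Step I:} Let $F(s)=1/((s+e)\log(s+e))$, which is convex and decreasing, and let $f=-F'$. Define
$$\mathcal{V}_n=\sum_vT'_n(v)F(S_n(v)),\qquad I=\sum_{k<\sigma,\ k\text{ good}}\frac{F(S_k(X_k))}{R_k(X_k)}.$$
A step from $x$ changes $\mathcal{V}$ by at most
$$\frac1{R(x)}\Big(\one_{\{\text{good}\}}F(S(x))-\sum_{w\sim x}T'(w)f(S(w)+1)\Big).$$
For a good step from a clean vertex of level at least $L/2$, (\ref{nb}) bounds the bracket by
$$F(s)-(s-\sqrt s)f(s+3\sqrt s)=F(s)\Big(-\frac1{\log s}+O(s^{-1/2})\Big)\leqslant-\frac{cF(s)}{\log h}.$$
Since $\mathcal{V}_0=0\leqslant\mathcal{V}_\sigma$, we obtain
\begin{equation}\label{Ibound}
I\leqslant C\log h\,(I_1+I_2).
\end{equation}
Here $I_1$ is the part of $I$ coming from clean vertices of level below $L/2$, and $I_2$ is the part coming from unclean vertices.

\textit{Step II:} Suppose that $x$ contributes to $I_1$. By Lemma \ref{basic}(d), its contribution is at most $L$. The vertex $x$ is early, and at a contributing step $S(x)\geqslant T(x)/2-D\lambda-2\geqslant2D\lambda$. So some neighbour $w$ has $T(w)\geqslant2\lambda$. As the step is ordinary, $u(w)\leqslant L$, and $w$ is early too. In both cases (i) and (ii), $x$ belongs to an early core. Thus $I_1\leqslant2L\mathcal{E}$.

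For an unclean vertex $x$, put $\xi'(x)=\sup_{n\leqslant\sigma}|u_n(x)-S_n(x)|$. Its contribution is at most
$$\sum_{j\leqslant e^{h+1}}\frac2jF\big((\log j-\xi'(x))_+\big)\leqslant C(\xi'(x)+\log h).$$
There are at most $C\Xi$ unclean vertices. By Lemma \ref{basic}(b), the sum of their $\xi'(x)$ is at most $C\lambda\Xi$. Thus $I_2\leqslant C\Xi\log h$, and (\ref{Ibound}) yields
\begin{equation}\label{Ifinal}
I\leqslant C(\log h)^2(\mathcal{E}+\Xi).
\end{equation}

\textit{Step III:} Let $u_\sigma(v)>5L$. Apart from at most $C\Xi$ vertices, we may assume that $v$ and its neighbours are clean. Then some $x\sim v$ has $T_\sigma(x)\geqslant4L/D$. So there is a good step from $x$ with $T(x)\geqslant3L/D$, and hence with $u(x)\geqslant L/D$.

By (\ref{nb}), at that time some $w\sim x$ has $T'(w)\geqslant s/(2D)$ and $S(w)\leqslant2s$. This vertex contributes at least $sF(2s)/(2D)\geqslant c/\log h$ to $I$. Each $w$ is obtained from at most $D^2$ vertices $v$. The number of vertices with $u_\sigma>5L$ is therefore at most $C\Xi+CI\log h$, and (\ref{Ifinal}) concludes. \ \rule{0.5em}{0.5em}

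\section{Proofs of Lemmas \ref{linear} and \ref{affine}}\label{second}
\subsection{Proof of Lemma \ref{linear}.}
We have $\log(n+2)\leqslant\Lambda_n\leqslant Dt_n+O(1)$. So $t_n\to\infty$, and $N_n$ and $h_n$ are $O(t_n)$. By Lemma \ref{basic}(a) and the Borel-Cantelli Lemma, the $i$-th visited vertex has $\xi\leqslant4\log i$ for all large $i$. Hence
\begin{equation}\label{defect}
\sup_v|u_n(v)-S_n(v)|=O(\log t_n).
\end{equation}
Let $n_j=\min\{n:t_n\geqslant j\}$, and call $\{n_j,\ldots,n_{j+1}-1\}$ the \textit{$j$-th window}. Every step after the first lasts at most $\frac12$, so for large $j$ a window lasts between $\frac12$ and $\frac32$. Let $a_j$ be the maximum of $u_n(X_n)$ over the $j$-th window, and put $g_j=(\log j)^3$.

\medskip
\textit{Step I:} We prove that almost surely, for all large $j$,
\begin{equation}\label{descent}
\text{the steps of window }j+1\text{ with }u_n(X_n)\leqslant a_j-g_j\text{ last at most }j^{-2}\text{ in total.}
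\end{equation}

Let $B$ be a finite set of vertices and $\partial$ an additional point. Give conductance $Z(x)Z(y)$ to each edge $\{x,y\}$ of $B$, and conductance $Z(x)$ to $\{x,\partial\}$. Let $\mathcal{G}_Z$ be the inverse of the operator
$$f\mapsto Z(x)f(x)+\sum_{y\in B,\,y\sim x}Z(x)Z(y)(f(x)-f(y)).$$
By the all minors matrix-tree theorem \cite{Cha}, $\mathcal{G}_Z(x,y)$ is a ratio of two sums of products of conductances. The denominator runs over spanning trees. The numerator runs over two-component spanning forests with $x,y$ in one component and $\partial$ in the other.

In particular, $\mathcal{G}_Z\geqslant0$, and multiplying one weight by $\rho\geqslant1$ multiplies $\mathcal{G}_Z(x,y)$ by at most $\rho^{D+1}$. Summing the defining equation gives $\sum_xZ(x)\mathcal{G}_Z(x,y)=1$. So $f_Z(x)=\sum_{y\in B}\mathcal{G}_Z(x,y)$ satisfies $f_Z(x)\leqslant|B|/Z(x)$. If $x$ and all its neighbours are in $B$, then
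$$\sum_{y\sim x}\frac{Z(y)}{R(x)}f_Z(y)=\Big(1+\frac1{R(x)}\Big)f_Z(x)-\frac1{Z(x)R(x)}.$$
Let $\varsigma$ be a stopping time, and put $\rho_n=\exp(-(D+1)(\Lambda_n-\Lambda_\varsigma)-(t_n-t_\varsigma))$. The preceding facts show that
\begin{equation}\label{supermart}
\rho_nf_{Z_n}(X_n)+e^{-1}\sum_{\varsigma\leqslant k<n}\frac{\rho_k}{Z_k(X_k)R_k(X_k)}
\end{equation}
is a supermartingale as long as $X_n$ and its neighbours are in $B$.

For an integer $r\leqslant j^2$, let $\varsigma$ be the first time in window $j$ at which $u_n(X_n)\geqslant r$. We work on the event that it exists and that $N_\varsigma\leqslant j^2$. Stop at the end of window $j+1$, or earlier if $\Lambda_n-\Lambda_\varsigma$ exceeds $\log^2j$. By Lemma \ref{basic}(c), an earlier stop has probability at most $e^{3D-\log^2j}$.

Before stopping, at most $2\log^2j$ new vertices are visited. So we can take for $B$ the set of vertices within distance $2\log^2j+1$ of the range at time $\varsigma$, and then $|B|\leqslant e^{C\log^2j}$. By (\ref{supermart}), the sum of $1/(Z_k(X_k)R_k(X_k))$ from $\varsigma$ until the stop has expectation at most $e^{C\log^2j-r}$. It exceeds $e^{g_j/2-r}$ with probability at most $e^{C\log^2j-g_j/2}$.

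These probabilities are summable over $j$ and $r\leqslant j^2$. Taking $r=\lfloor a_j\rfloor$, the duration in (\ref{descent}) is eventually at most $e^{a_j-g_j}e^{g_j/2-r}\leqslant j^{-2}$.

\medskip
\textit{Step II:} By (\ref{descent}), $a_{j+1}\geqslant a_j-g_j$ for large $j$. On $\mathcal{A}$, the sequence $\bar h_j=\max_{i<j}a_i$ tends to infinity, because $n\leqslant N_ne^{h_n}$. Let $k_j$ be the number of vertices of level at least $\bar h_j/2$ at time $n_j$, so that $k_j\leqslant Cj/\bar h_j$. We claim that, for large $j$,
\begin{equation}\label{stair}
k_jg_j\leqslant\bar h_j/2\quad\Longrightarrow\quad a_{j-1}\geqslant\bar h_j-k_jg_j.
\end{equation}
Indeed, choose $i<j$ with $a_i=\bar h_j$, and consider the strict running minima of $a_i,\ldots,a_{j-1}$. Consecutive ones differ by at most $g_j$. They are attained at distinct vertices, since the level of a vertex never decreases. If (\ref{stair}) failed, $k_j+1$ of them would be at least $\bar h_j/2$, which is impossible.

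\medskip
\textit{Step III:} Let $\Phi_j=\sum_vT_{n_j}(v)S_{n_j}(v)$ and $\bar t_j=t_{n_j}$. By (\ref{defect}),
\begin{equation}\label{Phiup}
\Phi_j\leqslant\bar t_j(\bar h_j+g_j).
\end{equation}
Put $\beta'=1/(1+\gamma)$ and fix $\beta\in(\frac12,\beta')$. Suppose that $j$ is large and $\bar h_j\geqslant j^\beta$. Then $k_jg_j\leqslant\bar h_jj^{-2b}$, where $b=(2\beta-1)/3$. Step $n$ increases $\sum_vT(v)S(v)$ by at least $2S_n(X_n)/R_n(X_n)$. So (\ref{defect}), (\ref{descent}) and (\ref{stair}) give
\begin{equation}\label{Philow}
\Phi_{j+1}-\Phi_j\geqslant2(1-j^{-b})\bar h_j(\bar t_{j+1}-\bar t_j).
\end{equation}
Together with (\ref{Phiup}), this implies
\begin{equation}\label{mono}
\log\frac{\Phi_{j+1}}{\bar t_{j+1}^{\,2}}\geqslant\log\frac{\Phi_j}{\bar t_j^{\,2}}-Cj^{-1-b}.
\end{equation}

If $n$ is large and $N_n\leqslant(\log n)^\gamma$, then $h_n\geqslant\frac12\log n$ and $t_n\leqslant2N_nh_n\leqslant4h_n^{1+\gamma}$. So on $\mathcal{A}$ there are arbitrarily large $j_0$ with $\bar h_{j_0}\geqslant j_0^{\beta'}/5$. For such a $j_0$, we have $\bar h_j\geqslant j^\beta$ on $[j_0,2j_0]$, and (\ref{Philow}) gives $\Phi_{2j_0}\geqslant j_0\bar h_{j_0}$.

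As long as (\ref{mono}) applies after $2j_0$, we have $\Phi_j/\bar t_j^{\,2}\geqslant j_0^{\beta'-1}/30$. By (\ref{Phiup}), this implies $\bar h_j\geqslant j^{\beta'}/30-g_j\geqslant j^\beta$. By induction, (\ref{Philow}) and (\ref{mono}) hold for all $j\geqslant j_0$.

Since $\Phi_j\leqslant\bar t_j^{\,2}$, the ratio $\Phi_j/j^2$ converges to a positive limit, which we call $1/\mu$. By (\ref{Phiup}), $\liminf\bar h_j/j\geqslant1/\mu$. Summing (\ref{Philow}) from $j$ to $(1+\epsilon)j$ gives $\limsup\bar h_j/j\leqslant(1+\epsilon/2)/\mu$ for each $\epsilon>0$. With (\ref{defect}), this proves (a).

The sum in (b) equals $t_nh_n-\sum_vT_n(v)S_n(v)+o(h_n^2)$, which is $o(h_n^2)$. Finally, $k_j$ is now bounded, so (c) follows from (\ref{descent}) and (\ref{stair}). \ \rule{0.5em}{0.5em}

\subsection{Proof of Lemma \ref{affine}.}
We shall use the \L ojasiewicz gradient inequality in the following form.

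\begin{theorem}(\L ojasiewicz \cite{Loj})\label{loj}
A real-analytic function $H$ on a Euclidean sphere has a finite set $\mathcal{C}$ of critical values. There are $c>0$ and $\theta\in[\frac12,1)$ such that $|\nabla H|\geqslant c\,\mathrm{dist}(H,\mathcal{C})^\theta$ everywhere.
\end{theorem}

We also need a crude concentration bound. For the $i$-th visited vertex $v$ and $w\sim v$, consider the number of jumps from $v$ to $w$ minus the sum of their conditional probabilities. By Azuma's maximal inequality, it stays within $e^{2r/3}$ of zero during the first $e^r$ visits to $v$, except with probability $2\exp(-e^{r/3}/2)$. We sum over integers $r$ and $i\leqslant r^2$, and recall that $N_n=O(h_n)$. Almost surely, for large $n$, all these differences are then $O(e^{2h_n/3})$ up to time $n$.

Let $\Sigma$ be a $\delta$-summit on $[s_0,s_1]$, so that $|\Sigma|\leqslant\kappa$. Below, $o(\cdot)$ refers to $s_0\to\infty$. All estimates are uniform in $s_1$, in $\Sigma$ and in $n\in[\nu(s_0),\nu(s_1)]$, and constants may depend on $\delta$ and $\kappa$.

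\medskip
\textit{Step I:} Let $U$ be a connected component of $\Sigma$, with adjacency matrix $A$. Put
$$|Z|=\sum_{v\in U}Z(v),\qquad r=\log|Z|,\qquad x=\Big(\frac{Z(v)}{|Z|}\Big)_{v\in U},\qquad H(x)=\langle x,Ax\rangle.$$
Every $v\in U$ has a neighbour $w$ with $T_n(w)\geqslant h_n/(2D)$. By Lemma \ref{linear}(b), $u_n(w)=h_n-o(h_n)$, so $w\in U$. Therefore $r=h_n+o(h_n)$, and both $x_v$ and $(Ax)_v$ are at least $e^{-\delta r/50}$. The neighbours of $U$ outside $U$ have weight at most $|Z|e^{-0.95\delta r}$. By Lemma \ref{basic}(d), $x_v\leqslant3(Ax)_v$, and so $H(x)\geqslant1/(3\kappa)$.

Cut the visits to $U$ into successive blocks. A block beginning in the state $(r,x)$ consists of $m=\lceil|Z|e^{-\delta r/2}\rceil$ visits. Let $m_v$ be the number of its visits to $v$, and put $\varepsilon=e^{-0.4\delta r}$.

During the block, $Z(w)=|Z|x_w(1+O(\varepsilon))$ and $R(v)=|Z|(Ax)_v(1+O(\varepsilon))$ on $U$. The number of entries into $U$ is at most the total weight of its outside neighbours, which is $O(m\varepsilon)$. Since $\delta\leqslant\frac14$, we also have $e^{2h_n/3}=O(m\varepsilon)$. Counting the arrivals at $w$, we obtain
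$$m_w=\sum_{v\in U,\,v\sim w}m_v\frac{x_w}{(Ax)_v}+O(m\varepsilon).$$
With $\phi_v=m_v/(mx_v(Ax)_v)$, this reads
$$\sum_{v\in U,\,v\sim w}x_vx_w(\phi_w-\phi_v)=O(\varepsilon).$$
Summing over the upper level sets of $\phi$ gives $x_vx_w|\phi_w-\phi_v|=O(\varepsilon)$ on every edge of $U$. Since $U$ is connected and $\sum_vm_v=m$, it follows that
\begin{equation}\label{freq}
\phi_v=1/H(x)+O(e^{-0.36\delta r}).
\end{equation}

Interpolate $Z$ linearly within blocks, and use $r$ as the time variable. By (\ref{freq}),
$$\dot x_v=\frac{x_v((Ax)_v-H(x))}{H(x)}+O(e^{-0.36\delta r}).$$
The point $y=(\sqrt{x_v})_{v\in U}$ lies on the unit sphere. Regarding $H$ as a polynomial in $y$ and taking its spherical gradient, we get
\begin{equation}\label{grad}
\Big|\dot y-\frac{\nabla H(y)}{8H(y)}\Big|\leqslant e(r):=Ce^{-\delta r/3}.
\end{equation}
By (\ref{freq}) again, a block increases $T(v)$ by $x_v/H(x)+o(1)$ times the increase of $r$. Since $r=h_n+o(h_n)$, for $s_0\leqslant s\leqslant s'\leqslant s_1$ and $v\in U$,
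\begin{equation}\label{tau}
\tau(s')(v)-\tau(s)(v)=\int_s^{s'}\frac{x_v(r)}{H(x(r))}\,dr+o(s').
\end{equation}
Here $x(r)$ is extended by constants, if necessary, near the ends of the interval.

\medskip
\textit{Step II:} Put $E(r)=H(y(r))-C_1e(r)^2$. If $C_1$ is large enough, (\ref{grad}) gives
\begin{equation}\label{Edot}
\dot E\geqslant c(|\nabla H|+e)^2.
\end{equation}
In particular, $\mu_U(r):=1/H(x(r))$ is nonincreasing up to a total error $o(1)$.

By Lemma \ref{linear}(c), the time spent outside $\Sigma$ between $\nu(s_0)$ and $\nu(s_1)$ is bounded. Summing (\ref{tau}) over all vertices of $\Sigma$ and using (\ref{lip}), we find
\begin{equation}\label{mass}
\int_s^{s'}\sum_U\mu_U(r)\,dr=\mu(s'-s)+o(s').
\end{equation}
Fix a small $\epsilon'>0$, and put $a=(1+\epsilon')s_0$ and $b=(1-\epsilon')s_1$. If $a\geqslant b$, the lemma holds with $q=0$ by (\ref{lip}), provided $\epsilon'$ is small enough. Otherwise, apply (\ref{mass}) on $[s_0,a]$ and on $[b,s_1]$. By monotonicity,
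$$\sum_U\mu_U(a)\leqslant\mu+o(1),\qquad\sum_U\mu_U(b)\geqslant\mu-o(1).$$
Each difference $\mu_U(a)-\mu_U(b)$ is at least $-o(1)$, so each is $o(1)$. Hence $E(b)-E(a)=o(1)$ in every component.

\medskip
\textit{Step III:} There are finitely many graphs with at most $\kappa$ vertices, so the constants of Theorem \ref{loj} can be chosen independently of $U$. As $\theta\geqslant\frac12$, we have $\mathrm{dist}(E,\mathcal{C})^\theta\leqslant C(|\nabla H|+e)$. By (\ref{grad}) and (\ref{Edot}),
$$|\dot y|\leqslant C(|\nabla H|+e)\leqslant\frac{C\dot E}{\mathrm{dist}(E,\mathcal{C})^\theta}.$$
The length of $y$ over $[a,b]$ is therefore at most $C(E(b)-E(a))^{1-\theta}=o(1)$.

Define $q=x(a)/H(x(a))$ on each component of $\Sigma$, and $q=0$ off $\Sigma$. By (\ref{tau}), for all $s\in[s_0,s_1]$,
$$\Vert\tau(s)-\tau(s_0)-(s-s_0)q\Vert\leqslant C\epsilon's+o(s).$$
Choosing $\epsilon'$ small completes the proof. \ \rule{0.5em}{0.5em}

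\section{Conclusion}
We have shown that accumulated attraction localizes the walk (\ref{walk}) almost surely on every triangle-free graph of bounded degree, and on every graph of bounded degree in the lazy case. The proof never identifies the limiting occupation measure, and it does not require unstable equilibria to be avoided.

The hypothesis on $G$ enters through the domination property (\ref{dom}), which turns any early core into a possible trap. When an edge lies in a triangle, the third vertex grows faster than both endpoints, and the edge is no longer a trap. Lemma \ref{falls} and Theorem \ref{Main2} remain valid in that case. To obtain Conjecture \ref{conj} in full, it would therefore suffice to prove the following weaker statement.

\begin{conjecture}
On every graph of bounded degree, there is $\gamma<1$ such that, almost surely, $N_n\leqslant(\log n)^\gamma$ for infinitely many $n$.
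\end{conjecture}

\end{document}
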